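\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fD}{\mathfrak D}
\newcommand{\hf}{\tfrac12}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1:}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\sq}{sq}

\begin{document}
\title[Central $L$-values of all elliptic curves]{Moments and distribution of the $L$-functions of all elliptic curves near the central point}
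\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the family of all elliptic curves over $\mathbb Q$ of height at most $X$, we prove the conjectured upper bound $(\log X)^{k(k-1)/2}$ for the $k$-th moment of the central $L$-value, for every $0\le k\le1$. For the maximum of $|L(s,E)|$ within $1/\log X$ of the central point we also prove the matching lower bound and the Keating--Snaith central limit theorem. All results are unconditional.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E$ be the elliptic curve $y^2=x^3+Ax+B$, with $L$-function $L(s,E)$ normalized to have center $s=\frac12$. The crudest substitute for $L(\frac12,E)$ is the partial Euler product
\[
\prod_{5\le p\le X}\frac{p}{\#E(\mathbb F_p)} .
\]
When $A$ and $B$ are chosen at random modulo every prime, the factors are independent. The logarithm of the product is then approximately normal, with mean $-\frac12\log\log X$ and variance $\log\log X$. The $k$-th moment of the product has order $(\log X)^{k(k-1)/2}$.

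The question is whether the $L$-functions themselves behave in this way. Let $\cF=\cF(X)$ be the set of elliptic curves with $A,B\in\Z$,
\[
|A|\le X^{1/3},\qquad |B|\le X^{1/2},\qquad\text{and no prime $p$ with }p^4\mid A,\ p^6\mid B .
\]
We write $\E$ for the average over $\cF$.

\subsection{The conjectures of Keating--Snaith and Young}

Keating and Snaith \cite{KS} predicted the moments of the central values in an orthogonal family, and a log-normal law for these values. For the family of all elliptic curves (with congruence conditions on $A$ and $B$), Young \cite[Conjecture 1.1]{Y3} made the prediction precise:
\begin{equation}\label{eq:conj}
\E\,L(\hf,E)^k\sim c_k(\log X)^{k(k-1)/2}.
\end{equation}
In particular the central values should be bounded on average.

\subsection{Earlier work}

For the quadratic twists of a fixed curve, Radziwi\l\l\ and Soundararajan \cite{RS} proved upper bounds of the conjectured order for $0\le k\le1$, and the upper bound half of the log-normal law. Their method starts from the evaluation of one moment twisted by a short Dirichlet polynomial; see \cite{McG} for a recent application. In two families with a zero density estimate, Hough \cite{Hou} obtained the log-normal law slightly to the right of the center. For conditional results in general families see \cite{LS}.

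The family $\cF$ is harder. It has only $X^{5/6}$ members, with conductors as large as $X$. Its root number involves $\mu(4A^3+27B^2)$, so that not even the first moment has been evaluated. Assuming the generalized Riemann hypothesis, Young \cite{Y2} evaluated the average of the first part of an unbalanced approximate functional equation. We know of no unconditional upper bound of the order \eqref{eq:conj} in the literature for any $k>0$.

\subsection{Main theorem}

For $E\in\cF(X)$ let
\[
L^*(E)=\max_{|s-1/2|\le1/\log X}|L(s,E)| .
\]

\begin{thm}\label{thm:main}
\textup{(a)} For every real $k$ with $0\le k\le1$, and all large $X$,
\[
\E\,L^*(E)^k\asymp_k(\log X)^{k(k-1)/2}.
\]
In particular $\E\,|L(\frac12,E)|^k\ll_k(\log X)^{k(k-1)/2}$.

\textup{(b)} As $X\to\infty$, the distribution over $\cF(X)$ of
\[
\frac{\log L^*(E)+\frac12\log\log X}{\sqrt{\log\log X}}
\]
tends to the standard normal distribution.
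\end{thm}

\begin{rem*}
For the central value itself we obtain only the upper bounds. A lower bound would need information about the root number and about zeros extremely close to $\frac12$, and we have none.
\end{rem*}

\subsection{Applications}

\subsubsection{Central values and derivatives}
By Cauchy's estimate,
\[
\E\,|L^{(j)}(\hf,E)|^k\ll_{j,k}(\log X)^{jk+k(k-1)/2}\qquad(j\ge0,\ 0\le k\le1).
\]
For fixed $v\in\mathbb R$, the proportion of $E\in\cF(X)$ with
\[
\log|L^{(j)}(\hf,E)|\ge(j-\hf)\log\log X+v\sqrt{\log\log X}
\]
is at most $(2\pi)^{-1/2}\int_v^\infty e^{-x^2/2}dx+o(1)$.

\subsubsection{Tate--Shafarevich groups}
Let
\[
S(E)=\frac{|L(\frac12,E)|\,\#E(\mathbb Q)_{\rm tors}^2}{\Omega_E\prod_pc_p}.
\]
When it is non-zero, this is the order of the Tate--Shafarevich group predicted by Birch and Swinnerton-Dyer. The torsion is bounded by Mazur's theorem. The part of the period integral with $x\ge2X^{1/6}$ shows that $\Omega_E\gg X^{-1/12}$. Therefore
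\[
\E\,S(E)\ll X^{1/12},
\]
and almost all curves have $S(E)\le X^{1/12}(\log X)^{-1/2+\varepsilon}$.

\subsection{Outline of the paper}

Section \ref{sec:prelim} fixes the notation. Put $T=X^{1/6}$. The approximate functional equation has length $T^3$. In section \ref{sec:level} we compute mean squares of general Dirichlet polynomials of length slightly more than $T^2$. We use Poisson summation and reciprocity there, as Young \cite{Y1} and Baier and Zhao \cite{BZ} do.

Section \ref{sec:mean} contains the main estimate. It reaches past $T^3$, but only for smooth sums of what are essentially the coefficients of $1/L(s,E)$. That complete exponential sums produce $1/L$ rather than $L$ is familiar from Hooley \cite{Ho}.

In section \ref{sec:weight} we construct a weight that imitates the Euler product, using the blocks of primes of \cite{Ha} and \cite{RS}. In section \ref{sec:proof} we apply Heath-Brown's identity \cite{HB} with the roles of $L$ and $1/L$ exchanged. This writes $L$ as a sum of products of two factors, each of which can be bounded in mean square.

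\section{The family and its exponential sums}\label{sec:prelim}

\subsection{Averages}

Let $\cL=\log T$ and $\fD=4A^3+27B^2$. We have $\#\cF\asymp T^5$. Fix a Schwartz function $W\ge0$ on $\mathbb R^2$, of integral $1$ and positive on $[-1,1]^2$, such that $\widehat W(u,v)=\iint W(x,y)e(ux+vy)\,dx\,dy$ is supported in $[-1,1]^2$. Put
\[
\E_Wh=T^{-5}\sum_{A,B\in\Z}W(A/T^2,B/T^3)\,h(A,B).
\]
Then $\E h\ll\E_Wh$ for $h\ge0$.

Let $\bE$ be the expectation for Haar measure on $\widehat\Z^2$. Let $\bE'$ be the same expectation conditioned on there being no $p$ with $p^4\mid A$ and $p^6\mid B$. If $|h|\le1$ and $h$ has period $q$, M\"obius inversion gives
\begin{equation}\label{eq:equi}
\E h=\bE'h+O(q^2T^{-2}).
\end{equation}

\subsection{The $L$-function}

For any $A,B$ and $p\ge5$ let
\[
\lambda(p)=-\frac1{\sqrt p}\sum_{x\bmod p}\leg{x^3+Ax+B}{p},\qquad
L_p(s)=\Big(1-\frac{\lambda(p)}{p^s}+\frac{1_{p\nmid\fD}}{p^{2s}}\Big)^{-1}.
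\]
Extend $\lambda$ multiplicatively to squarefree integers. We have $|\lambda(p)|\le2$, $\bE\lambda(p)=0$, $\bE\lambda(p)^2=1-1/p$ and $\bE1_{p\mid\fD}=1/p$.

For $E\in\cF$ the equation is minimal at all $p\ge5$. Hence $L(s,E)=L_6(s)\prod_{p\ge5}L_p(s)$, where $L_6$ is the product of the factors at $2$ and $3$. Note that $|L_6(s)|\asymp1$ for $\Re s\ge\frac12$. By modularity \cite{BCDT}, $L(s,E)$ is entire and
\[
L(1-s,E)=\mathcal X(s)L(s,E),\qquad
\mathcal X(s)=\pm\Big(\frac{\sqrt{N_E}}{2\pi}\Big)^{2s-1}\frac{\Gamma(\frac12+s)}{\Gamma(\frac32-s)},
\]
with conductor $N_E\ll T^6$.

\subsection{The sums $\alpha_f(m)$}

For $m\ne0$, the symbol $\leg hm$ is the Jacobi symbol whose denominator is the odd part of $|m|$. For odd $m>0$ let $\epsilon_m=1$ or $i$ according as $m\equiv1$ or $3\pmod4$. For $f\in\Z[x]$ and $(m,6)=1$ define
\begin{align*}
\alpha_f(m)&=m^{-3/2}\sum_{\substack{h\bmod m\\(h,m)=1}}\ \sum_{x,y\bmod m}e\Big(\frac{h(f(x)-y^2)}m\Big)\\
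&=\frac{\bar\epsilon_m}m\sum_{h,x\bmod m}\leg hm e\Big(\frac{hf(x)}m\Big).
\end{align*}
Put $\alpha_f(m)=0$ if $(m,6)>1$. We drop the subscript when $f=x^3+Ax+B$.

The function $\alpha$ is multiplicative. If $y^2=f(x)$ has $n_v$ solutions modulo $p^v$, then $\alpha(p^v)=p^{-v/2}(n_v-pn_{v-1})$. So $\alpha(p)=-\lambda(p)$, and $\alpha(p^v)=0$ for $v\ge2$ and $p\nmid\fD$. By orthogonality, $\bE|\alpha(m)|^2\le1$.

The letter $\fn$ always denotes a squarefull number.

\begin{lem}\label{lem:beta}
Let $\beta_y=\sum_{y<\fn\le T^{3.1}}|\alpha(\fn)|\fn^{-1/2}$. Then $\beta_y\ll T^\varepsilon$ on $\cF$, and $\E\beta_y\ll y^{-1/25}$.
\end{lem}

\begin{proof}
Let $E\in\cF$, $p\ge5$ and $x\in\Z_p$. Some root $e$ of $f$ has $v_p(x-e)<2$, since otherwise $p^4\mid A$ and $p^6\mid B$. If $p^{2j}\mid f(x)$, it follows that some root $e'$ has $v_p(x-e')>j-1$. This confines $x$ to three classes modulo $p^j$. Hence $n_v\le\sum_{j\le v/2}2p^j\cdot3p^{v-j}$ and $\alpha(p^v)\ll vp^{v/2}$. There are $O(T^\varepsilon)$ numbers $\fn\le T^{3.1}$ with $\rad\fn\mid\fD$, and the first claim follows.

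By periodicity, $\E|\alpha(\fn)|^2\ll(1+\fn/T^2)(1+\fn/T^3)\ll\fn^{2/5}$. The proportion of curves with $\rad\fn\mid\fD$ is $\ll1/\rad\fn$. So $\E|\alpha(\fn)|\ll\fn^{1/5}(\rad\fn)^{-1/2}$. The second claim follows because $\sum\fn^{-13/50}(\rad\fn)^{-1/2}$ converges.
\end{proof}

\subsection{Standard estimates}

Let $\sq(n)^2$ be the largest square dividing $n$. Besides Weil's bound for exponential sums with polynomial phase, we use the following facts (see \cite{IK}, and \cite[Theorem 7.1]{Va} for the second).

\begin{enumerate}
\item[(S1)] The congruence $x^2\equiv a\pmod n$ has $\ll n^\varepsilon\sq((a,n))$ solutions. A polynomial of degree at most $2$ and content $g\ne0$ has $\ll gn^{1/2+\varepsilon}$ roots modulo $n$.
\item[(S2)] (Hua) If $(a,n)=1$, then $\sum_{x\bmod n}e((ax^3+bx)/n)\ll n^{2/3+\varepsilon}$.
\item[(S3)] (Completion) Let $\chi$ be a character of modulus at most $Z$ and conductor $n_*$, and let $I$ be an interval of length at most $Z$. Then $\sum_{h\in I}\chi(h)e(\beta h)\ll Z^{1+\varepsilon}n_*^{-1/2}$ for all real $\beta$. The same bound then holds with $h$ restricted to a progression.
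\item[(S4)] (Large sieve) If $x$ runs over fractions modulo $1$ of denominator at most $Q$, then $\sum_{m\le M}|\sum_xc_xe(mx)|^2\ll(M+Q^2)\sum|c_x|^2$.
\end{enumerate}

\subsection{Two conventions}

In sections \ref{sec:level} and \ref{sec:mean}, $P$ is a fixed small power of $T$, and $c,C$ are positive \emph{absolute} constants which may change from line to line. We write $U\preceq V$ for $U\ll P^CV$. This absorbs factors $T^\varepsilon$.

Our estimates there have the shape $\Sigma\preceq VT^{-c}$. To \emph{trim} a set of terms depending on a parameter $D$ is to show that it contributes $\preceq VD^{-c}$, to discard it, and to replace $P$ by a fixed power of $PD$. This is legitimate: a final bound $\preceq V(D^{-c}+D^CT^{-c})$ suffices, on taking for $D$ a small power of $T$.

\section{Equidistribution beyond $T^4$}\label{sec:level}

Call a Dirichlet series $\sum a_nn^{-s}$ \emph{admissible} if it is supported on products of primes $5\le p\le T^4$ and has the following property. If $n=m\fn$ with $m$ squarefree and prime to $\fn$, then $a_n=\lambda(m)g_n$, where $g_n$ is a function of the quantities $\lambda(p)$ and $1_{p\mid\fD}$ for $p\mid\fn$, and $g_n\ll_\varepsilon n^\varepsilon$ uniformly. Sums and products of boundedly many admissible series are admissible.

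\begin{prop}\label{prop:level}
There is an absolute $\delta\in(0,\frac1{100})$ such that every admissible series satisfies
\[
\sum_{n\le T^{4+\delta}}n^{-1/2}\,|\E_Wa_n-\bE a_n|\ll T^{-\delta}.
\]
\end{prop}

\begin{proof}
Let $P=T^\delta$. Fix $\fn$, put $d=\rad\fn$, and write $\mathfrak e(m)=|\E_Wa_{m\fn}-\bE a_{m\fn}|$. Since $\sum\fn^{-1/2}\ll\cL$, it is enough to prove
\begin{equation}\label{eq:levelgoal}
\sum_{m\asymp M}\mathfrak e(m)\preceq M^{1/2}T^{-c}\qquad(Md^2\le PT^4).
\end{equation}

\step1 Poisson summation in $A,B$. Write $g_{m\fn}=\sum\hat g(j,h)e((jA+hB)/d)$. This function is invariant under $(A,B)\mapsto(u^4A,u^6B)$ for units $u$ modulo $d$. Averaging over $u$ and using Weil's bound gives $\hat g(j,h)\preceq d^{-1/2}(d,j,h)^{1/2}$. Since $\lambda(m)=\mu(m)\alpha(m)$, we find
\[
\mathfrak e(m)=\frac1m\bigg|\sum_{(j,h)\ne0}\leg hm e\Big(\frac{j^3\overline{dh^2}}m\Big)\hat g(j\bar m,h\bar m)\widehat W\Big(\frac{jT^2}{md},\frac{hT^3}{md}\Big)\bigg| .
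\]
Terms with $h=0$ occur only for $m=1$. They contribute $\preceq d^{1/2}T^{-2}\preceq T^{-1}$.

\step2 Poisson summation in $j$. For $h\ne0$ use
\[
\frac{\overline{dh^2}}m\equiv-\frac{\bar m}{dh^2}+\frac1{mdh^2}\pmod1 .
\]
The terms with $h\neq0$ become
\[
\frac1{md}\sum_{h,r}\leg hm\frac{I_{h,r}S_{h,r}}{|h|},\qquad
S_{h,r}=\frac1{|h|}\sum_{j\bmod dh^2}\hat g(j\bar m,h\bar m)\,e\Big(\frac{rj-\bar mj^3}{dh^2}\Big),
\]
\[
I_{h,r}=\int\widehat W\Big(\frac{yT^2}{md},\frac{hT^3}{md}\Big)e\Big(\frac{y^3/m-ry}{dh^2}\Big)dy .
\]
On the support we have $y^2/m\ll P$ and $(md/T^2)/(dh^2)\gg1/P$. Integration by parts lets us assume $|r|\le P^2$. The third derivative test gives $I_{h,r}\ll(mdh^2)^{1/3}$.

In $S_{h,r}$ the phase is linear on each class $j\equiv x\pmod{dh}$, and the sum over the class vanishes unless $3x^2\equiv rm\pmod h$. By (S1), $S_{h,r}\preceq d^{1/2}(d,h)^{1/2}\sq(h)$. The factor $(d,h)^{1/2}\sq(h)$ is $\preceq1$ on average over $h$. So the terms with $|h|\le\upsilon Md/T^3$ contribute
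\[
\preceq M^{1/2}\cdot(Md^2/T^4)^{1/2}\,d^{-1/2}\,\upsilon^{2/3}
\]
to \eqref{eq:levelgoal}, and only $\upsilon\ll1$ occurs. After trimming, we may assume that $d\preceq1$, that $T^4\preceq M\preceq T^4$, and that $T\preceq|h|\preceq T$.

\step3 Cancellation in $h$. Write $h=h_0h_1$, where $h_1$ is the product of the primes $p\nmid6d$ dividing $h$ exactly once. The sum $S_{h,r}$ factors. Its factor at $p\mid h_1$ is at most $2$ in size, and its factor modulo $dh_0^2$ is $\preceq|h_0|^{1/3}$ by (S2). Since $\sum_{|h_0|>D}|h_0|^{-2/3}\preceq D^{-1/6}$, we may trim $|h_0|>D$.

Fix $r$, $h_0$, and the class of $h_1$ modulo $24dh_0^2$. Then $\leg hmS_{h,r}$ is a quantity $\preceq1$ independent of $h_1$, times
\[
F_{h_1}(m)=\prod_{p\mid h_1}\leg mp\frac1p\sum_{j\bmod p^2}e\Big(\frac{u_p(rj-\bar mj^3)}{p^2}\Big),
\]
for certain units $u_p$ independent of $m$. Each factor has period $p^2$ and mean zero in $m$. So the frequencies of $F_{h_1}$ have denominators which are multiples of $h_1$ and divide $h_1^2$. Different $h_1$ therefore have no frequency in common. By (S4), for every interval $I$ in our range,
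\[
\sum_{m\asymp M}\Big|\sum_{h_1\in I}F_{h_1}(m)\Big|^2\preceq T^5 .
\]
The weight $I_{h,r}/(md|h|)$ is $\preceq T^{-3}$, and its derivative in $h$ is $\preceq T^{-4}$. Partial summation and Cauchy--Schwarz bound the left side of \eqref{eq:levelgoal} by $\preceq T^{3/2}\preceq M^{1/2}T^{-1/2}$.
\end{proof}

\section{Mean square of long smooth sums}\label{sec:mean}

In this section we prove the following estimate.

\begin{thm}\label{thm:mean}
Let $w$ be a smooth function on $(0,\infty)$ which vanishes beyond $PT^3$ and satisfies $x^jw^{(j)}(x)\ll_jP^j$. Let $|\rho_\ell|\le P$ and
\[
\gamma(n)=1_{(n,6)=1}\,\frac{w(n)}{\sqrt n}\sum_{\ell\mid n,\ \ell\le P}\rho_\ell .
\]
Then
\[
\E_W\Big|\sum_n\gamma(n)\alpha(n)\Big|^2\ll\sum_n|\gamma(n)|^2+P^CT^{-c}.
\]
\end{thm}

\subsection{The example of coprime moduli}

This subsection is a guide and is not used in the proofs. Open the square and consider coprime $m_1,m_2\approx T^3$. Poisson summation in $A,B$ and reciprocity lead to
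\[
T^{-9}\sum_{\Delta\approx T^3}\ \sum_{j\approx T^4}\ \sum_{m_1,m_2}\leg{\Delta}{m_1m_2}e\Big(-\frac{j^3\,\overline{m_1m_2}}{\Delta^2}\Big),
\]
whose trivial bound is $T^4$. The phase $j^3/m_1m_2$ is homogeneous of degree one and the modulus is a square. So the Fourier transform in $(j,m_1,m_2)$ is supported on a hypersurface, and the sum becomes
\[
T^{-5}\sum_{\Delta\approx T^3}\ \sum_{r\approx T^2}\ \sum_{\substack{N_1,N_2\approx T^3\\N_1N_2\equiv r^3\ (\Delta^2)}}\leg r\Delta .
\]
The trivial bound is now $T^\varepsilon$, and the Jacobi symbol will give a power saving.

Common factors of $m_1$ and $m_2$ cannot be removed cheaply. We avoid them by adding non-monic cubics to the family. The device is modelled on unfolding against an Eisenstein series on $G_2$, where Fourier coefficients are indexed by cubic forms (see \cite{JR}), but the argument is elementary.

\subsection{A formula for Jacobi symbols}

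Let $(h_1,m_1)$ and $(h_2,m_2)$ be coprime pairs with $m_1m_2\ne0$ and $\Delta=h_1m_2-h_2m_1\ne0$. The vectors $(h_1,h_2)$ and $(m_1,m_2)$ span the lattice
\[
\Lambda_t=\{(n_1,n_2)\in\Z^2:n_2\equiv tn_1\bmod\Delta\}
\]
for a unique unit $t$ modulo $\Delta$. Let $(\cdot,\cdot)_v$ be the Hilbert symbol.

\begin{lem}\label{lem:jacobi}
We have
\[
\leg{h_1}{m_1}\leg{h_2}{m_2}\leg t\Delta=(m_1m_2,\Delta m_2)_2\,(m_1m_2,\Delta m_2)_\infty .
\]
\end{lem}

\begin{proof}
By the product formula, it suffices to show that an odd prime $p$ contributes $(m_1m_2,\Delta m_2)_p$ to the left side. If $p$ divides at most one of $m_1,m_2,\Delta$, this follows by reducing the definitions of $\Delta$ and $t$ modulo $p$. Otherwise $p$ divides all three, and $t\equiv h_2/h_1\pmod p$. The relation $(x,1-x)_p=1$ with $x=h_2m_1/h_1m_2$ then expands to
\[
(h_1,m_1)_p(h_2,m_2)_p(t,\Delta)_p(m_1m_2,\Delta m_2)_p=1.\qedhere
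\]
\end{proof}

\subsection{Adding the non-monic cubics}

For $f=ax^3+bx^2+c_1x+c_0$ define $A_f,B_f$ by
\[
a^2f(x/a)=(x+b/3)^3+A_f(x+b/3)+B_f .
\]
Put
\[
\mathcal Q=T^{-5}\sum_{a\ge1}a\sum_{0\le b<3a}\ \sum_{c_0,c_1\in\Z}W\Big(\frac{A_f}{T^2},\frac{B_f}{T^3}\Big)\Big|\sum_m\gamma(am)\alpha_f(m)\Big|^2 .
\]
All terms are non-negative, and those with $a=1$, $b=0$ give the left side of Theorem \ref{thm:mean}. It suffices to bound $\mathcal Q$.

\begin{prop}\label{prop:identity}
We have $\mathcal Q=O(\sum|\gamma(n)|^2)+\mathcal Q'$, where
\begin{align*}
\mathcal Q'={}&\sum_{\Delta\ne0}\ \sum_{\substack{t,s\bmod\Delta\\(t,\Delta)=1}}\leg t\Delta
\sum_{\substack{n\in\Lambda_t\\n_1,n_2>0}}\frac{\gamma(n_1)\overline{\gamma(n_2)}}{n_1n_2}\,\bar\epsilon_{n_1n_2}(n_1n_2,\Delta)_2\sum_{y\in-3sn_2/\Delta+\Z}\\
&\times e\Big(\frac{\Delta y^3}{27n_1n_2}-\frac{ts^2}\Delta\Big(y+\frac{s(tn_1+n_2)}\Delta\Big)\Big)\widehat W\Big(\frac{T^2\Delta y}{3n_1n_2},\frac{T^3\Delta}{n_1n_2}\Big).
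\end{align*}
\end{prop}

\begin{proof}
Open the square, with variables $m_i,h_i,x_i$, and put $r_i=h_i/m_i$ and $n_i=am_i$. Poisson summation in $c_0,c_1$ gives frequencies
\[
\xi_0\equiv r_1-r_2,\qquad\xi_1\equiv r_1x_1-r_2x_2\pmod1 .
\]
Note that $dA_f\,dB_f=a^3\,dc_0\,dc_1$.

\step1 The terms with $\xi_0=0$. Here $m_1=m_2=m$, $h_1=h_2=h$, and $\xi_1=j/m$ with $j\equiv h(x_1-x_2)\pmod m$ and $|j|\le am/T^2$. The terms with $j=0$ give
\[
3\sum_n|\gamma(n)|^2\sum_{am=n}\frac{\varphi(m)}n=3\sum_n|\gamma(n)|^2 .
\]
For $j\ne0$ the sum over $x_2$ is a quadratic Gauss sum with leading coefficient $3aj/m$. It is at most $(3am(j,m))^{1/2}$. These terms give $\ll\sum|\gamma(n)|^2n^{1/2+\varepsilon}T^{-2}$, which is acceptable.

\step2 New variables for $\xi_0\ne0$. Choose representatives $h_i$ with $\xi_0=r_1-r_2=\Delta/m_1m_2$. They are unique up to adding a multiple of $(m_1,m_2)$. So the data $(m_i,h_i,\xi_0)$ correspond bijectively to $\Delta$, a unit $t$, and a primitive vector $(m_1,m_2)$ of $\Lambda_t$ with positive entries.

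Put $\xi=\xi_1/\xi_0$ and $\tau_i=(x_i-\xi)/m_i$. The conditions $x_1-x_2\in\Z$ and $\xi_1\equiv r_1x_1-r_2x_2$ say that $(\tau_1,-\tau_2)$ lies in the dual lattice of $\Lambda_t$. Hence, for a unique $s$ modulo $\Delta$, we may choose the representatives $x_i$ so that $\tau_1=ts/\Delta$ and $\tau_2=s/\Delta$. The data $(x_1,x_2,\xi_1)$ correspond bijectively to $s$ and $\xi\in-sm_2/\Delta+\Z$.

As $b$ and $\xi$ vary, $y=3a\xi+b$ runs once through $-3sn_2/\Delta+\Z$. As $a$ and $(m_1,m_2)$ vary, $n$ runs once through \emph{all} positive vectors of $\Lambda_t$.

\step3 The phase. Use divided differences and the relation $r_i(x_i-\xi)=\tau_ih_i$. For integral $f$ we get
\begin{align*}
r_1f(x_1)-r_2f(x_2)-\xi_0f(\xi)&=\tau_1h_1f[\xi,x_1]-\tau_2h_2f[\xi,x_2]\\
&=(\tau_1h_1-\tau_2h_2)f[x_1,x_2]-\tau_1\tau_2\Delta\,f[\xi,x_1,x_2].
\end{align*}
The first term is an integer. In the second, $\tau_1\tau_2\Delta=ts^2/\Delta$ and
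\[
f[\xi,x_1,x_2]=a(\xi+x_1+x_2)+b=y+s(tn_1+n_2)/\Delta .
\]

\step4 The remaining factors. We have $a^2f(\xi)=y^3/27+A_fy/3+B_f$, and so
\[
\iint W\,e(\xi_0f(\xi))\,dc_0\,dc_1=\frac{T^5}{a^3}\,e\Big(\frac{\Delta y^3}{27n_1n_2}\Big)\widehat W\Big(\frac{T^2\Delta y}{3n_1n_2},\frac{T^3\Delta}{n_1n_2}\Big).
\]
The powers of $a$ combine with $1/m_1m_2$ to give $1/n_1n_2$. By Lemma \ref{lem:jacobi},
\[
\bar\epsilon_{m_1}\epsilon_{m_2}\leg{h_1}{m_1}\leg{h_2}{m_2}=\leg t\Delta\bar\epsilon_{m_1m_2}(m_1m_2,\Delta)_2 .
\]
Finally $m_1m_2\equiv n_1n_2\pmod8$, because $a$ is odd.
\end{proof}

\subsection{The dual sum}

We must show that $\mathcal Q'\preceq T^{-c}$. Fix the divisors $\ell_1,\ell_2$ in $\gamma(n_1),\gamma(n_2)$, and fix the class of $\Delta$ in $\mathbb Q_2^\times$ modulo squares. The arithmetic factors in $n_1,n_2$ then have period $q=24\ell_1\ell_2$. At a cost $\preceq1$ we replace them by one character $e((j_1n_1+j_2n_2)/q)$.

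Use smooth partitions of unity to localize $n_i\asymp M_i$ and $|\Delta|\asymp K$. Put $M^2=M_1M_2$ and $y_0^3=M^2/K$. Localize $|y|\asymp Y^{1/3}y_0$ with $Y>1$ dyadic, or $|y|\ll y_0$, in which case we put $Y=1$. The support of $\widehat W$ gives
\begin{equation}\label{eq:ranges}
K\ll M^2/T^3\preceq M,\qquad Y\ll M^4/(K^2T^6).
\end{equation}
Put $R=KY^{2/3}/y_0$.

The triples $(y,n_1,n_2)$ form a lattice of covolume $|\Delta|$. Its dual consists of the forms $j(y+3sn_2/\Delta)+u(tn_1-n_2)/\Delta+u'n_1$ with $j,u,u'\in\Z$. Poisson summation produces the linear phases $-ry/\Delta-(N_1'n_1+N_2'n_2)/\Delta^2$, where $N_i'=N_i-j_i\Delta^2/q$ and
\[
r=ts^2-j\Delta,\qquad N_1=t^2s^3-ut\Delta-u'\Delta^2,\qquad N_2=ts^3-3js\Delta+u\Delta .
\]
A triple of integers $(r,N_1,N_2)$ arises from $(t,s)$ if and only if
\begin{equation}\label{eq:cong}
\begin{gathered}
r\equiv ts^2,\qquad N_2\equiv ts^3\pmod\Delta,\\
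N_1+tN_2-3rts+t^2s^3\equiv0\pmod{\Delta^2}.
\end{gathered}
\end{equation}
These conditions depend only on $t,s$ modulo $\Delta$. They imply $N_1N_2\equiv r^3\pmod{\Delta^2}$, so that
\[
J=q^2(r^3-N_1'N_2')/\Delta^2
\]
is an integer. Put $J^*=\max(|J|,1)$.

Let $\kappa_\Delta$ be the number of solutions $(t,s)$ of \eqref{eq:cong} with $t$ a unit, and let $\cK_\Delta$ be the sum of $\leg t\Delta$ over them. Both are multiplicative in $\Delta$. If $(r,\Delta)=1$, then necessarily $s\equiv N_2/r$ and $t\equiv r/s^2$, and
\begin{equation}\label{eq:generic}
\kappa_\Delta=1_{\Delta^2\mid r^3-N_1N_2},\qquad\cK_\Delta=\leg r\Delta\kappa_\Delta .
\end{equation}

After rescaling the variables, our piece of $\mathcal Q'$ is
\[
\frac1{RM}\sum_{\Delta,r,N_1,N_2}\cK_\Delta\,\Psi,\qquad
\Psi=Y\int_{\mathbb R^3}V(x)\,e\big(Y\phi(x)-\omega\cdot x\big)\,dx .
\]
Here $\theta=\Delta/K$ and
\[
\phi(x)=\frac{\theta x_0^3}{27x_1x_2},\qquad\omega_0=\frac{rY^{1/3}y_0}\Delta,\qquad\omega_i=\frac{N_i'M_i}{\Delta^2}\quad(i=1,2).
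\]
The amplitude $V$ is smooth in $x$ and $\theta$, with derivatives of order $j$ of size $\ll P^j$. It is supported where $x_1,x_2,|\theta|\asymp1$ and $x_0\ll1$, with $|x_0|\asymp1$ if $Y>1$. Our goal is
\begin{equation}\label{eq:goal}
\sum\cK_\Delta\Psi\preceq RM\,T^{-c}.
\end{equation}

\begin{lem}\label{lem:integral}
We have $\Psi\preceq1$. With a negligible error, the sum may be restricted to the terms with
\[
r\preceq R,\qquad N_i'\preceq YK^2/M_i,\qquad J\preceq1,
\]
and with $N_1',N_2'\preceq K$ whenever $rN_1'N_2'=0$.
\end{lem}

\begin{proof}
We claim that $\Psi\preceq1$, and that $\Psi\ll_jT^{-j}(1+|\omega|)^{-j}$ unless
\begin{equation}\label{eq:support}
\omega\preceq Y,\qquad\omega_0^3-Y\theta\omega_1\omega_2\preceq Y^2,\qquad Y\preceq1\ \text{ or }\ \omega_0\omega_1\omega_2\ne0 .
\end{equation}
For $Y\le P^{10}$ this follows by integration by parts.

For larger $Y$, partition the range of $(x_1/x_0,x_2/x_0)$ smoothly into squares of side $Y^{-1/2}$. On the square with center $z$ write $x=x_0(1,z)+Y^{-1/2}(0,u)$. Since $\phi$ is homogeneous of degree one, $Y(\phi(x)-\nabla\phi(1,z)\cdot x)$ has bounded derivatives in $(x_0,u)$. So the square contributes $O(1)$ to $\Psi$, and its contribution is negligible unless $\omega'=\omega-Y\nabla\phi(1,z)$ satisfies
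\[
\omega'\cdot(1,z)\ll P^2,\qquad\omega'\ll P^2Y^{1/2}.
\]
The map $z\mapsto\nabla\phi(1,z)$ is bi-Lipschitz, so this happens for $\preceq1$ squares. The coordinates of $\nabla\phi$ have size $\asymp1$. The polynomial $\omega_0^3-\theta\omega_1\omega_2$ vanishes at $\nabla\phi(1,z)$, and its gradient there is proportional to $(1,z)$. Taylor's formula now gives \eqref{eq:support}.

The lemma is a translation of \eqref{eq:support}. The second condition says $J\preceq YK^2/M^2$, which is $\ll M^2/T^6\preceq1$ by \eqref{eq:ranges}. If $Y\preceq1$, then $N_i'\preceq K^2/M_i\preceq K$.
\end{proof}

\subsection{Multiplicities}

Let $\Delta_0$ be the largest divisor of $\Delta$ composed of primes dividing $qJ^*r$.

\begin{lem}\label{lem:mult}
The sum of $\kappa_\Delta$ over the terms of Lemma \ref{lem:integral} with $r\ne0$ and $\Delta_0\ge D$ is $\preceq KRD^{-1/12}$.
\end{lem}

\begin{proof}
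\step1 For given $J,r,\Delta$ there are $\preceq1$ pairs $(N_1,N_2)$. If $N_1'N_2'\ne0$, this is the divisor bound. Otherwise $\Delta^2\mid q^2r^3$, and $r\equiv ts^2$ gives $\Delta\mid qs^3$. Then $qN_1'$ and $qN_2'$ are multiples of $\Delta$ of size $\preceq K$.

\step2 A local bound. Let $p^v\,\|\,\Delta$ and $e=\min(v_p(r),v+1)$. If $e=0$, then $\kappa_{p^v}\le1$. If $0<e<v$, then $v_p(s)=e/2$ and $rs\equiv N_2$. So there are at most $\min(p^e,p^{v-e/2})$ values of $s$, and at most $p^e$ values of $t$ for each. If $e\ge v$, there are at most $p^{\lfloor v/2\rfloor}$ values of $s$. In all cases
\[
\kappa_{p^v}\le p^{e+v}\,p^{-v/3}.
\]
For $e\ge1$ the same counts give $\kappa_{p^v}\le p^{e+v-2}$, unless $(e,v)$ is $(1,1)$, $(2,2)$ or $(2,3)$.

We show that $\kappa_{p^v}\le4p^{e+v-2}$ in these three cases if $p\nmid qJ^*$. In the first case we may take $s=0$. Two values of $t$ would force $p^2\mid N_1$ and $p^2\mid N_2$, hence $v_p(J)=1$, which is excluded. In the other cases fix $t$ and put $s=p\sigma$, $r=p^2r'$. Then \eqref{eq:cong} determines $t\sigma^3-3r'\sigma$ modulo $p^{2v-3}$. For $v=2$ this leaves at most three values of $\sigma$ modulo $p$. For $v=3$, the congruence $t\sigma^2\equiv r'$ leaves two classes modulo $p$. In each class the next digit of $\sigma$ satisfies a quadratic congruence with unit leading coefficient.

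\step3 Summation. Fix $J$, $\Delta_0$, and the exponents $e$ for $p\mid\Delta_0$. The number of pairs $(\Delta,r)$ is $\preceq KR\prod p^{-e-v}$. Insert the factor $(\Delta_0/D)^{1/12}\ge1$ and sum. We get $KRD^{-1/12}$ times an Euler product. Its factors are $O(1)$ for $p\mid qJ^*$, and for other $p$ they are at most
\[
1+\sum_{v\ge1}4(v+1)\,p^{v/12-\max(2,v/3)}=1+O(p^{-3/2}).\qedhere
\]
\end{proof}

\subsection{A twisted divisor sum}

\begin{prop}\label{prop:divisor}
Let $J$ be an integer with $|J|\le P$. Let $\Pi:\Z^4\to\mathbb C$ be bounded by $1$ and have period $q\le P$. Let $\Psi$ be a function bounded by $1$, supported in $[-P,P]^4$, with Lipschitz constant at most $P$. Then
\[
\sum_{\substack{N_1N_2=r^3-Jl^2\\l>0\text{ odd}}}\leg rl\Pi(r,l,N_1,N_2)\,\Psi\Big(\frac r{T^2},\frac l{T^3},\frac{N_1}{T^3},\frac{N_2}{T^3}\Big)\preceq T^{5-c}.
\]
\end{prop}

\begin{proof}
\step1 Reductions. Only coprime $r,l$ contribute. If $N_1N_2=0$, then $l=1$, and these terms give $\preceq T^3$. Any other pair $(r,l)$ has $\preceq1$ pairs $(N_1,N_2)$. If $J=0$, we sum over $l$ first, and (S3) gives $\preceq T^4$.

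Suppose $J\ne0$, and enlarge $q$ so that $8J\mid q$. Using Lipschitz cutoffs, trim the terms with $|r|<T^2/D$, with $l<T^3/D$, or with $|N_1|<T^3/D$. In the last case, for each $r$, the number $l^2$ lies in an interval of length $\preceq T^6/D$. Trim also the terms with $(r,q^\infty)>D$.

Fix the sign of $N_1$. Replace $r$ by $r_0r$, where $r_0\mid q^\infty$ is fixed and the new $r$ is positive and prime to $q$. By reciprocity the symbol becomes $\leg lr$, times a periodic factor which we put into $\Pi$. With $J'=Jr_0^3$ the equation reads
\[
\det S=-J'r^3,\qquad S=\begin{pmatrix}N_1&Jl\\Jl&-JN_2\end{pmatrix}.
\]
Since $(r,l)=1$, we may assume that $n=N_1$ is prime to $r$.

\step2 Factoring $S$. There is a unique $u$ with $0\le u<r$ and $Jl=nu+rx$ for some $x\in\Z$. Then
\begin{equation}\label{eq:factor}
S=g^{\mathsf T}S'g,\qquad g=\begin{pmatrix}1&u\\0&r\end{pmatrix},\quad S'=\begin{pmatrix}n&x\\x&n'\end{pmatrix},\quad x^2-nn'=J'r .
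\end{equation}
The entry $n'$ is an integer, because $nn'$ and $r^2n'$ are. We have $\leg lr=\leg Jr\leg nr\leg ur$. Since $J'r$ is a square modulo $n$, the product formula gives
\[
\leg nr=\prod_{v\mid q\infty}(n,J'r)_v .
\]
The right side is periodic in $n$ and $r$ once $(n,q^\infty)$ is fixed.

Now sum over all integral pairs $(g,S')$ as in \eqref{eq:factor}, and detect $(n,r)=1$ by M\"obius inversion. For any given $n$ and $r$ there are $\preceq(n,r)^{1/2}$ pairs in the support of $\Psi$. Indeed (S1) bounds the number of $x$ modulo $n$, and each class contains $\preceq1$ pairs because $T^3\preceq|n|$. We may therefore trim the M\"obius divisors larger than $D$, and the terms with $(n,q^\infty)>D$. It remains to bound
\[
\sum_{g,S'}\leg ur\Pi\,\Psi,
\]
with a new periodic function $\Pi$ of $r$ and $S$, supported on odd $r$.

\step3 Reduction theory. The matrices $g$ with $(u,r)=1$ represent the left $SL_2(\Z)$-orbits of integer matrices of determinant $r$ with primitive columns. The sum over $S'$ depends only on the orbit. We choose instead representatives whose rows $h=(h_1,h_2)$ and $m=(m_1,m_2)$ satisfy
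\[
|m|\le|h|,\qquad2|h\cdot m|\le|m|^2 .
\]
Away from the boundary of this region, each orbit has exactly two.

For such $g$ we have $|h||m|\asymp r$. So the off-diagonal entry of $S'=g^{-\mathsf T}Sg^{-1}$ is $\preceq T$. By the divisor bound each $g$ has $\preceq T$ matrices $S'$, unless $J'r$ is a square. Those $r$ contribute $\preceq T^4$ by the count in Step 2. There are $\preceq T^4/D^2$ matrices $g$ with $|m|<T/D$, and we trim them. Now all seven entries of $g$ and $S'$ are $\preceq T$, and every $g$ has $\preceq T$ matrices $S'$ of this size.

Cut the seven-dimensional range into cubes of side $T/D$. Replace $\Psi$ by a constant on each cube. Discard the cubes in which $g$ meets the boundary of its region, and the terms with $m_1m_2=0$. The boundary lies on finitely many quadrics, so the error is $\preceq T^5/D$, and this too is trimmed.

\step4 The circle method. Fix a cube, the classes of all the variables modulo a period of $\Pi$ divisible by $8$, and the values of $m_1,m_2$. By Lemma \ref{lem:jacobi},
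\[
\leg ur=\pm\leg{h_1}{m_1}\leg{h_2}{m_2}
\]
with a constant sign. The right side vanishes if a column of $g$ is not primitive. Detect the equation
\[
S_{12}'^{\,2}-S'_{11}S'_{22}=J'(h_1m_2-h_2m_1)
\]
by an integral over $[0,1]$. By Cauchy--Schwarz and Parseval, the exponential sum over $S'$ has $L^1$ norm $\preceq T^{1/2}\cdot T$. By (S3), the supremum of the sum over $h_i$, summed over $m_i$, is $\preceq T^{3/2}$. The total is $\preceq T^{9/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mean}}

We prove \eqref{eq:goal}.

\step1 The terms with $r=0$. By \eqref{eq:ranges}, $RM\ge K^{4/3}M^{1/3}\gg K^{3/2}T^{1/2}$. So a bound $\preceq K^{3/2}$ is enough. Here $\Delta\mid s^2$ and $qN_i'=b_i\Delta$ with integers $b_i\preceq1$. From \eqref{eq:cong},
\[
b_1+b_2t+(qs^3/\Delta)t^2\equiv0\pmod\Delta .
\]
If $(b_1,b_2)\ne0$, then (S1) gives $\kappa_\Delta\preceq\sq(\Delta)K^{1/2}$, whose sum over $\Delta$ is $\preceq K^{3/2}$.

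If $b_1=b_2=0$, the conditions at $p\nmid q$ do not involve $t$. So $\cK_\Delta=0$ unless $\Delta=ez^2$ with $e\mid q$. In that case $z^4\mid qs^3$, so $z\rad z$ divides $qs$, and $\kappa_\Delta\preceq Kz/\rad z$. The sum over $z\ll K^{1/2}$ is again $\preceq K^{3/2}$.

\step2 The terms with $r\ne0$. By Lemma \ref{lem:mult} and \eqref{eq:ranges}, we may trim the pieces with $K<M/D$ and the terms with $\Delta_0>D$. Then \eqref{eq:ranges} shows that $Y\preceq1$, that $K,M_1,M_2$ are within a factor $P^C$ of $T^3$, and that $R$ is within such a factor of $T^2$.

Fix $J$, $\Delta_0$ and the sign of $\Delta$, and write $|\Delta|=\Delta_0l$. By \eqref{eq:generic}, $\cK_\Delta=\cK_{\Delta_0}\leg rl$. The variables satisfy
\[
(qN_1')(q^2N_2')=(qr)^3-qJ\Delta_0^2\,l^2 .
\]
The Jacobi symbol enforces $(r,l)=1$. The factor $\cK_{\Delta_0}\leg ql$ and all the other conditions are periodic in $(qr,l,qN_1',q^2N_2')$ modulo $q^2J^*\Delta_0^2$. After a smooth cutoff, $\Psi$ is a weight of the kind allowed in Proposition \ref{prop:divisor}, up to a factor $\preceq1$. That proposition gives the bound $\preceq T^{5-c}\preceq RMT^{-c}$. \qed

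\section{A substitute for the Euler product}\label{sec:weight}

From now on we fix $k\in[0,1]$ and put $\kappa=k/2$. Let $\delta$ be as in Proposition \ref{prop:level}. Fix $\eta>0$ much smaller than $\delta$, and so small that the last term in Theorem \ref{thm:mean} is $O(1)$ for $P=T^\eta$. Put
\[
z=T^{\eta/1000},\qquad z_1=T^{\eta/4},\qquad\langle t\rangle=1+\cL|t| .
\]
Constants, including $C$, may now depend on $k$ and $\eta$. Products and sums over $p$ run over $5\le p\le T^4$.

\subsection{Types}

Let $\cS=\sum_p\lambda(p)p^{-1/2}$, so that $\bE e^{k\cS}\asymp\cL^{k^2/2}$. Put $\bE_kh=\bE(he^{k\cS})/\bE e^{k\cS}$. Distinct primes remain independent for $\bE_k$.

An admissible series $F$ has \emph{type} $(a,b)$ if, for every $q\ge1$,
\[
\bE_k\big|F(\hf+it)\,e^{-a\cS}\cL^{-b}\big|^q\ll_q\langle t\rangle^{C_q}.
\]
By H\"older's inequality, types add under multiplication.

A \emph{cutoff} of $F=\sum a_nn^{-s}$ is a series $\sum a_n\psi(\log n/\cL)n^{-s}$ with a fixed $\psi\in C_c^\infty(\mathbb R)$. It equals $\int\hat\psi(\xi)F(s+i\xi/\cL)\,d\xi$ with $\hat\psi$ rapidly decreasing. So cutoffs preserve the type.

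Fix a smooth $\psi_1:\mathbb R\to[0,1]$ which is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$. Define weights of Selberg type by
\[
\rho_\ell=\mu(\ell)\,\psi_1\Big(\frac{\log\ell}{\log z}\Big)\prod_{p\mid\ell}(1+\kappa),\qquad\varpi(n)=\sum_{\ell\mid n}\rho_\ell .
\]
As in \cite[Appendix D]{GT}, we use them through the formula
\begin{equation}\label{eq:varpi}
\varpi(n)=\int\hat\psi_1(\xi)\prod_{p\mid n}\big(1-(1+\kappa)p^{-i\xi/\log z}\big)\,d\xi .
\end{equation}
Put
\[
L^\circ=\prod_pL_p,\qquad Z=\prod_p(1-p^{-2s}),\qquad H=\prod_p(1+\kappa\lambda(p)p^{-s}),
\]
and let $U=\sum\varpi(n)\alpha(n)n^{-s}$, summed over squarefree products of our primes. The coefficients of $U$ and $H$ agree for $n\le z^{1/2}$.

\begin{lem}\label{lem:types}
The series $L^\circ$, $Z$ and $H$ have types $(1,-\frac12)$, $(0,-1)$ and $(\kappa,-\frac12\kappa^2)$. Their reciprocals have the opposite types. The series $U$ has the same type as $H$.
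\end{lem}

\begin{proof}
All these series are admissible; for $1/H$ note that $|\kappa\lambda(p)|\le1$. By \eqref{eq:varpi}, $U$ is an average of Euler products, and we treat each of them separately. Let $\Theta=\langle t\rangle+|\xi|$ and $\theta_p=\min(1,\Theta\log p/\cL)$. In each case the Euler factor at $\frac12+it$ is at most
\[
\exp\Big((a+u_p)\frac{\lambda(p)}{\sqrt p}+\frac{b_p}p+O\Big(\frac{\theta_p}p+\frac1{p^{3/2}}\Big)\Big)
\]
in absolute value. Here $u_p\ll\theta_p$ is a constant, and $b_p$ is a bounded function of $A,B$ modulo $p$ with $\bE b_p=b+O(1/p)$. Now use independence, together with
\[
\bE_k\lambda(p)\ll p^{-1/2},\qquad\bE_kb_p=b+O(p^{-1/2}),\qquad\sum_p\frac{\theta_p}p\le\log\Theta+O(1).\qedhere
\]
\end{proof}

\subsection{The weight}

Let $K_*$ be a large constant. Put $K_0=\cL$ and $K_j=\lceil(\log K_{j-1})^2\rceil$, and continue as long as $K_j\ge K_*$. Put $T_0=4$ and $T_j=T^{1/K_j^3}$. Define
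\[
\cS_j=\sum_{T_{j-1}<p\le T_j}\frac{\lambda(p)}{\sqrt p},\qquad
\cE=\exp\Big(\sum_{j\ge1}\cS_j\,1_{|\cS_j|\le K_j}\Big).
\]
Note that $\cE^{\pm1}\ll T^\varepsilon$. Let $\nu$ be the measure on $\cF$ given by
\[
\int h\,d\nu=\cL^{-k^2/2}\,\E(h\,\cE^k).
\]

\begin{prop}\label{prop:weighted}
We have $\nu(\cF)\asymp1$. If $F$ is a Dirichlet polynomial of type $(a,b)$, with $|a|\le2$, and of length at most $T^{2+\delta/4}$, then
\[
\int\big|F(\hf+it)\,\cE^{-a}\cL^{-b}\big|^2d\nu\ll\langle t\rangle^C .
\]
\end{prop}

\begin{proof}
\step1 Polynomial majorants. For $|a|\le5$ put
\[
\cN_a=\prod_{j\ge1}\cN_{a,j},\qquad
\cN_{a,j}=\bigg(\sum_{0\le i\le K_j^2}\frac{(a\cS_j/2)^i}{i!}\bigg)^2+\Big(\frac{\cS_j}{K_j}\Big)^{2K_j}.
\]
This is the value at $\frac12$ of an admissible polynomial of length at most $T^{4/K_*}\le T^{\delta/12}$. If $|\cS_j|>K_j$, then $\cN_{a,j}\ge1$. Otherwise $\cN_{a,j}\ge e^{a\cS_j}(1-e^{-K_j})$. Hence $\cE^a\ll\cN_a$.

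In the other direction, the inequality $u\le e^{u-1}$ and the tail of the exponential series give
\begin{equation}\label{eq:N}
\cN_{a,j}=e^{a\cS_j}\big(1+O(e^{C|\cS_j|-2K_j})\big).
\end{equation}
The sum of $1/p$ over the $j$-th block is $\ll\sqrt{K_j}$, so $\bE_ke^{C|\cS_j|}\le\exp O(\sqrt{K_j})$. Beyond the last block the sum of $1/p$ is bounded. By independence, $\bE_k(\cN_ae^{-a\cS})^q\ll_q1$ for every $q$.

\step2 The mean square. By Proposition \ref{prop:level} and Cauchy--Schwarz for $\bE_k$,
\[
\E\big(\cE^{k-2a}|F|^2\big)\ll\E_W\big(\cN_{k-2a}|F|^2\big)\ll\bE\big(\cN_{k-2a}|F|^2\big)+T^{-\delta}\ll\cL^{k^2/2+2b}\langle t\rangle^C .
\]
The case $F=1$ gives $\nu(\cF)\ll1$.

\step3 The total mass. In the same way $\E(\cN_k^2\cE^{-k})\ll\cL^{k^2/2}$. The laws of $\lambda(p)$ for $\bE$ and $\bE'$ differ by $O(p^{-10})$. So \eqref{eq:equi} and \eqref{eq:N} give $\E\cN_k\gg\cL^{k^2/2}$. By Cauchy--Schwarz, $\E\cE^k\gg\cL^{k^2/2}$.
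\end{proof}

\section{The $L$-function near the central point}\label{sec:proof}

Write $F\equiv G$ if two Dirichlet series have the same coefficients for $n\le T^{3+\eta/2}$. Put
\[
\cR=\cE\,\cL^{-1/2}.
\]
We shall show that $L^*(E)$ has the size of $\cR$.

\subsection{The long factor}

Choose cutoffs $U_s$ and $U_l$ of $U$ with $U\equiv U_s+U_l$, where $U_s$ has length at most $T^{2+\delta/5}$ and $U_l$ is supported on $T^{2+\delta/10}\le n\le T^{3+3\eta/4}$.

\begin{lem}\label{lem:long}
On the line $s=\frac12+it$ we can write $U_l=U_l^\#+U_l'$, where
\[
\int\big|U_l^\#\,\cE^{-\kappa}\cL^{\kappa^2/2}\big|^2d\nu\ll\langle t\rangle^C,\qquad
\big(\E|U_l'|^{4/3}\big)^{3/4}\ll z^{-1}\langle t\rangle^C .
\]
\end{lem}

\begin{proof}
Let $\varsigma(n)=\sum_{d^2\mid n,\,d\le z_1}\mu(d)$. It depends only on the squarefull part $\fn$ of $n$. It equals $1$ for $\fn=1$ and $0$ for $1<\fn\le z_1^2$. Put
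\[
G^\#=\sum\varsigma(n)\alpha(n)n^{-s},\qquad U^\#=\sum\varsigma(n)\varpi(n)\alpha(n)n^{-s},
\]
and let $U_l^\#$ be the cutoff of $U^\#$ corresponding to $U_l$.

\step1 The main part. By \eqref{eq:varpi} and Cauchy--Schwarz, the sum of $\varpi(n)^2/n$ over squarefree $n\le T^4$ prime to $6$ is $\ll\cL^{\kappa^2}$. The other $n$ contribute $\ll T^\varepsilon/z_1$ to $\sum\varsigma(n)^2\varpi(n)^2/n$. Theorem \ref{thm:mean} for $|t|\le T^\eta$, and the trivial bound for larger $t$, give
\[
\E|U_l^\#|^2\ll\cL^{\kappa^2}\langle t\rangle^C .
\]
Since $2\kappa=k$, this is the first claim. Likewise, a cutoff of $G^\#$ of length at most $T^{3+\eta}$ has mean square $\ll T^\varepsilon\langle t\rangle^C$.

\step2 The difference. Let $G=\prod_p(1-\lambda(p)p^{-s})$. Sorting $n$ by its squarefull part gives $U^\#=U+GH_1$, where, with $\ell'=\ell/(\ell,\fn)$,
\[
H_1=\sum_{\fn>z_1^2}\frac{\varsigma(\fn)\alpha(\fn)}{\fn^s}\sum_\ell\frac{\rho_\ell\,\alpha(\ell')}{\ell'^{\,s}}\prod_{p\mid\ell\fn}(1-\lambda(p)p^{-s})^{-1}.
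\]
Similarly $G^\#=G(1+H_0)$, where $H_0$ is the part of $H_1$ with $\ell=1$. Hence
\[
U=U^\#-G^\#H_2,\qquad H_2=H_1\sum_{j\ge0}(-H_0)^j .
\]
For a series with coefficients $a_n$, let $\|\cdot\|$ denote $\sum_{n\le T^{3+\eta}}|a_n|n^{-1/2}$. This is submultiplicative, and only boundedly many $j$ matter. With $\beta=\beta_{z_1^2}$ as in Lemma \ref{lem:beta}, we have $\|H_0\|\ll T^\varepsilon\beta\ll T^{2\varepsilon}$ and $\|H_1\|\ll zT^\varepsilon\beta$. That lemma therefore gives
\[
\big(\E\|H_2\|^4\big)^{1/4}\ll zT^\varepsilon z_1^{-1/50}\ll z^{-2}.
\]
The function $-U_l'$ is a cutoff of $G^\#H_2$. It is unchanged if we truncate $H_2$ at $T^{3+\eta}$ and replace $G^\#$ by a suitable cutoff of that length. Write it as an integral of shifts of this product, and apply H\"older's inequality.
\end{proof}

\subsection{Factoring the $L$-function}

\begin{prop}\label{prop:P}
There is an admissible Dirichlet polynomial $\cP\equiv L^\circ$ with
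\[
\int|\cP(\hf+it)|\,\cR^{-1}d\nu\ll\langle t\rangle^C .
\]
\end{prop}

\begin{proof}
\step1 A short series. Put $\widetilde L_p=L_p/(1-p^{-2s})$ and $V=L^\circ U/Z$. Then
\[
V=\sum_\ell\frac{\rho_\ell\,\alpha(\ell)}{\ell^s}\prod_{p\mid\ell}\widetilde L_p\prod_{p\nmid\ell}(1-\lambda(p)p^{-s})\widetilde L_p .
\]
For $p\nmid\fD$ the last factor has no terms in $p^{-s}$ or $p^{-2s}$. So on $\cF$ the coefficients of $V$ satisfy $\sum|v_n|n^{-2/5}\ll zT^\varepsilon$.

Write $V\equiv V'+V''$. Here $V'$ is a cutoff of $V$ of length $z_1$ which agrees with $V$ up to $z_1^{1/2}$, and $V''$ is the truncation of $V-V'$. Then $V''\ll z^{-1}$ on the critical line.

\step2 The identity. Let $N$ be a cutoff of $1/H$ of length $z$ which agrees with $1/H$ up to $z^{1/2}$. The polynomial $1-NU_s$ has type $(0,0)$ and is supported on $z^{1/2}<n\le T^{2+\delta/4}$. Write it as a bounded sum of cutoffs $C_i$, with $C_i$ supported on $T^{x_i}\le n\le T^{(1+\eta)x_i}$. For a large constant $j_0$,
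\[
L^\circ\equiv Z\,N\,(V'+V'')\sum_{0\le j\le j_0}\Big(\sum_iC_i-NU_l\Big)^j .
\]
Expand the right side, and delete the products whose supports are forced to begin beyond $T^{3+\eta/2}$. Call the result $\cP$. Up to sign, its terms containing $V'$ are
\begin{align*}
\text{(I)}\quad&Z\,NV'\,C_{i_1}\cdots C_{i_j},&&x_{i_1}+\dots+x_{i_j}\le3+\eta/2,\\
\text{(II)}\quad&Z\,U_l\,N^2V'\,C_{i_1}\cdots C_{i_j},&&x_{i_1}+\dots+x_{i_j}\le1-\delta/10+\eta/2 .
\end{align*}
The factor $Z$ does not depend on $E$, and is $\ll\cL^{-1}\langle t\rangle^C$ by Lemma \ref{lem:types}. The types of the other factors add up to $(1,\frac12)$.

\step3 Terms (I). Apart from $Z$, each factor has length at most $T^{2+\delta/4}$, and the product of the lengths is at most $T^{3+\delta/4}$. We can collect the factors into two polynomials of length at most $T^{2+\delta/4}$. If some factor is longer than $T$, it forms one of the two. Otherwise we multiply factors together until the length first exceeds $T$, or none are left. Cauchy--Schwarz and Proposition \ref{prop:weighted} give the required bound.

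\step4 Terms (II). The polynomial $F=N^2V'C_{i_1}\cdots C_{i_j}$ has length at most $T$. For $U_l^\#F$ we use Cauchy--Schwarz, Lemma \ref{lem:long} and Proposition \ref{prop:weighted}. That proposition, applied to $F^2$, also gives $\E|F|^4\ll T^\varepsilon\langle t\rangle^C$. So $\E|U_l'F|\ll z^{-1}T^\varepsilon\langle t\rangle^C$, which is more than enough.

Finally, consider a term containing $V''$. The same arguments show that the product of its other factors has mean absolute value $\ll T^\varepsilon\langle t\rangle^C$. Since $V''\ll z^{-1}$, this term is acceptable too.
\end{proof}

\subsection{Main theorem}

We can now prove Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\step1 One controlling quantity. Let $\cM$ be a cutoff of $1/L^\circ$ of length $T$ which agrees with $1/L^\circ$ up to $T^{1/2}$. For a large integer $C_0$ put
\[
\Xi=1+\cL\int_{\mathbb R}\Big(\frac{|\cP(\frac12+it)|}{\cR}+\cR\,|\cM(\hf+it)|\Big)\frac{dt}{\langle t\rangle^{C_0}} .
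\]
By Propositions \ref{prop:weighted} and \ref{prop:P},
\begin{equation}\label{eq:Xi}
\int\Xi\,d\nu\ll1 .
\end{equation}
Divide $\cP$ and $\cM$ by $(1+\cL(s-\frac12))^{C_0}$ and apply Cauchy's formula in the half-plane $\Re s\ge\frac12$. For $\Re s\ge\frac12+1/\cL$ we get
\begin{equation}\label{eq:PM}
\cP(s)\ll\Xi\,\cR\,\langle s-\hf\rangle^{C_0},\qquad\cM(s)\ll\Xi\,\cR^{-1}\langle s-\hf\rangle^{C_0}.
\end{equation}
The polynomial $\cM\cP-1$ is supported on $n>T^{1/2}$. Apply the maximum principle to $(\cM\cP-1)T^{(s-1/2)/2}(1+\cL(s-\frac12))^{-2C_0}$. At $s_R=\frac12+R/\cL$, with $R\ge2$, it gives
\begin{equation}\label{eq:near1}
\cM\cP(s_R)-1\ll\Xi^2R^{2C_0}e^{-R/2}.
\end{equation}

\step2 The approximate functional equation. Let $\psi_0$ be smooth, of integral $1$, and supported in $[3,3+\eta/4]$. Put $\mathfrak k(w)=w^{-1}\int\psi_0(x)T^{xw}dx$. For every $j$,
\[
\mathfrak k(w)\ll_j|w|^{-1}\langle w\rangle^{-j}\max\big(T^{3\Re w},T^{(3+\eta/4)\Re w}\big).
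\]
For $|s-\frac12|\le\frac14$, Cauchy's theorem and the functional equation give
\[
L(s,E)=\frac1{2\pi i}\int_{(2)}L(u,E)\big[\mathfrak k(u-s)-\mathcal X(u)\,\mathfrak k(1-u-s)\big]du .
\]
We have $L(u,E)\equiv L_6\cP(u)$. Moving the line far to the right shows that we may replace $L(u,E)$ by $L_6\cP(u)$, with an error $O(T^{-1})$. Recall that $\cR\gg T^{-\varepsilon}$.

Fix $R\ge2$ and let $T$ be large. Move the line to $\Re u=\frac12+3R/\cL$ and use \eqref{eq:PM}. This gives
\begin{equation}\label{eq:upper}
L(s,E)\ll_R\Xi\,\cR\qquad(|s-\hf|\le2R/\cL).
\end{equation}
In particular $L^*(E)\ll\Xi\,\cR$. For $s=s_R$ move the line instead to $\Re u=\frac12+1/\cL$, crossing the pole at $u=s_R$. This gives
\begin{equation}\label{eq:sR}
L(s_R,E)=L_6\cP(s_R)+O(e^{-3R}\,\Xi\,\cR+T^{-1}),
\end{equation}
with an implied constant independent of $R$.

\step3 The lower bound. Fix $\Xi_0$ and suppose that $\Xi\le\Xi_0$. If $R$ is large in terms of $\Xi_0$, then \eqref{eq:PM} and \eqref{eq:near1} give $|\cP(s_R)|\gg\cR/(\Xi_0R^{C_0})$. By \eqref{eq:sR}, $|L(s_R,E)|\gg_{\Xi_0}\cR$. Apply the three circles theorem with center $\frac12$ and radii $1/\log X$, $R/\cL$ and $2R/\cL$, and use \eqref{eq:upper}. We obtain
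\begin{equation}\label{eq:two}
L^*(E)\asymp_{\Xi_0}\cR\qquad\text{whenever }\Xi\le\Xi_0 .
\end{equation}

\step4 Proof of (a). By the definitions of $\nu$ and $\cR$,
\[
\E\,L^*(E)^k=\cL^{k(k-1)/2}\int\big(L^*(E)/\cR\big)^kd\nu .
\]
The integral is $\ll\int\Xi\,d\nu\ll1$. If $\Xi_0$ is a large constant, then \eqref{eq:Xi} and $\nu(\cF)\gg1$ show that the set $\{\Xi\le\Xi_0\}$ has measure $\gg1$. By \eqref{eq:two} the integral is also $\gg1$.

\step5 Proof of (b). Take $k=0$, so that $\nu$ is the uniform probability measure on $\cF$. By \eqref{eq:Xi} and \eqref{eq:two}, the quantity
\[
\log L^*(E)+\hf\log\cL-\log\cE
\]
is bounded in probability.

By \eqref{eq:equi}, every fixed moment of $\cS_1$ over $\cF$ agrees up to $o(1)$ with the same moment for $\bE'$. For $\bE'$, the sum $\cS_1$ has independent bounded terms, mean $O(1)$, and variance $\sim\log\cL$. So $\cS_1/\sqrt{\log\cL}$ tends to the standard normal distribution over $\cF$.

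In particular $|\cS_1|\le K_1$ with probability tending to $1$. On that event $\log\cE=\cS_1+O(K_2)$, and $K_2\ll(\log\log\cL)^2$. Since $\log\cL=\log\log X+O(1)$, part (b) follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BZ} S. Baier and L. Zhao, \emph{On the low-lying zeros of Hasse--Weil $L$-functions for elliptic curves}, Adv. Math. 219 (2008).

\bibitem{BCDT} C. Breuil, B. Conrad, F. Diamond and R. Taylor, \emph{On the modularity of elliptic curves over $\mathbb Q$: wild 3-adic exercises}, J. Amer. Math. Soc. 14 (2001).

\bibitem{GT} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).

\bibitem{Ha} A. J. Harper, \emph{Sharp conditional bounds for moments of the Riemann zeta function}, arXiv:1305.4618.

\bibitem{HB} D. R. Heath-Brown, \emph{Prime numbers in short intervals and a generalized Vaughan identity}, Canad. J. Math. 34 (1982).

\bibitem{Ho} C. Hooley, \emph{On Waring's problem}, Acta Math. 157 (1986).

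\bibitem{Hou} B. Hough, \emph{The distribution of the logarithm in an orthogonal and a symplectic family of $L$-functions}, Forum Math. 26 (2014).

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem{JR} D. Jiang and S. Rallis, \emph{Fourier coefficients of Eisenstein series of the exceptional group of type $G_2$}, Pacific J. Math. 181 (1997).

\bibitem{KS} J. P. Keating and N. C. Snaith, \emph{Random matrix theory and $L$-functions at $s=1/2$}, Comm. Math. Phys. 214 (2000).

\bibitem{LS} D. Lesesvre and A. I. Suriajaya, \emph{A connection between low-lying zeros and central values of $L$-functions}, arXiv:2605.12688.

\bibitem{McG} L. McGoldrick, \emph{Distribution of central values of Hecke $L$-functions of $n$-th order characters}, arXiv:2610.17144.

\bibitem{RS} M. Radziwi\l\l\ and K. Soundararajan, \emph{Moments and distribution of central $L$-values of quadratic twists of elliptic curves}, Invent. Math. 202 (2015).

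\bibitem{Va} R. C. Vaughan, \emph{The Hardy--Littlewood Method}, 2nd ed., Cambridge Univ. Press, 1997.

\bibitem{Y1} M. P. Young, \emph{Low-lying zeros of families of elliptic curves}, J. Amer. Math. Soc. 19 (2006).

\bibitem{Y2} M. P. Young, \emph{On the non-vanishing of elliptic curve $L$-functions at the central point}, Proc. London Math. Soc. 93 (2006).

\bibitem{Y3} M. P. Young, \emph{Moments of the critical values of families of elliptic curves, with applications}, Canad. J. Math. 62 (2010); arXiv:0708.4042.

\end{thebibliography}
\end{document}
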